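\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gen}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\setcounter{tocdepth}{1}
\title{Local-global principles for representations of quadratic forms of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

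\begin{abstract}
We prove a local-global principle for representations of forms in $m\le(1-\varepsilon)n$ variables by unimodular definite forms in $n$ variables, with a threshold that is polynomial in $n$. For an arbitrary definite form of large rank we prove Siegel's asymptotic formula in the same range, with a saving whose exponent is linear in $n$. The proof rests on an entropy estimate, uniform in the dimension, for the orthogonal complement of a random representation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{General comments.}
Unless we say otherwise, a \emph{lattice} is a free $\Z$-module of finite rank with a positive definite integral symmetric bilinear form. Let $L$ and $T$ be lattices of ranks $n$ and $m$. We write $r(L,T)$ for the number of primitive isometric embeddings $T\to L$, and call $T$ \emph{locally representable} if such an embedding exists over every $\Z_\ell$. Siegel computed the average $r(\gen,T)$ of $r(L',T)$ as $L'$ runs over the genus $\gen$ of $L$, with weights proportional to $1/|\OO(L')|$. It is positive when $T$ is locally representable. One wants to know how large $\min(T)=\min_{x\ne0}\langle x,x\rangle$ must be to force $r(L,T)>0$, and how fast $r(L,T)/r(\gen,T)$ tends to $1$.

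The classical methods require $n\ge 2m+3$. Ellenberg and Venkatesh \cite{EV} reached bounded codimension by means of Ratner's theorem, and asked for an effective version with a reasonable rate. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} obtained a relative error $\min(T)^{-1/A}$ whenever $n\ge m+3$. Here $A$, like their threshold, is an unspecified function of $n$.

We show that, once the codimension is a fixed positive fraction of $n$, the rate improves linearly with the dimension and the threshold is only polynomial in it.

\subsection{Statement of theorems.}

\begin{thm}\label{thm:poly}
For every $\varepsilon>0$ there are $n_0$ and $C$ with the following property. Let $L$ be a unimodular lattice of rank $n\ge n_0$. Then $L$ represents every locally representable lattice $T$ of rank $m\le(1-\varepsilon)n$ with squarefree determinant and $\min(T)\ge n^C$. Moreover
\[
\Big|\frac{r(L,T)}{r(\gen,T)}-1\Big|\le \min(T)^{-(n-m)/30}.
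\]
\end{thm}

For $L=\Z^n$ the local conditions are automatic. Thus, for large $m$, every form in $m$ variables with squarefree determinant and minimum at least $m^C$ is a sum of $\lceil1.01m\rceil$ squares of integral linear forms, where $C$ is an absolute constant.

The threshold is best possible apart from the value of $C$. Indeed, take $n-m\sim\varepsilon n$, and let $T$ be diagonal with distinct prime entries in $[R,2R]$. Siegel's formula for the genus of $\Z^n$ gives $r(\gen,T)=e^{O(n^2)}R^{m(n-m-1)/2}n^{-m(2n-m)/4}$. If $R=n^{C}$ with $1<C<(1+\varepsilon)/2\varepsilon$, this is less than $1$, so some class fails to represent $T$.

\begin{thm}\label{thm:error}
For every $\varepsilon>0$ there is $n_0$ with the following property. Let $L$ be any lattice of rank $n\ge n_0$. For all locally representable $T$ of rank $m\le(1-\varepsilon)n$ with squarefree determinant,
\[
\frac{r(L,T)}{r(\gen,T)}=1+O_L\Big(\min(T)^{4-n/4}+\min(T)^{4-(n-m)/2}\Big).
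\]
\end{thm}

Up to an additive constant, $n/4$ is the exponent that Deligne's bound gives for $m=1$, and one cannot hope for more. We suspect that $(n-m)/2$ is also correct up to an additive constant, but have not proved this; see Section \ref{problems}. Our method gives nothing new in bounded codimension, and we have not computed $n_0$ or $C$.

\subsection{The role of the orthogonal complement.}
Choose a representation $X:T\to L$ at random, with $L$ varying over the genus, and let $N$ be the orthogonal complement of its image $XT$. Fix a prime $p$ and let $q$ be a power of $p$. The probability that $N/qN$ takes a given value is a normalized representation number of $T$ by the sublattice $XT+qL$. This number depends only on the sublattice, and not on the lattice $L$ in which we found it. We may therefore compute it from several base points. This elementary remark is the main way in which we use the action of the stabilizer $\OO(N\otimes\Q_p)$.

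\subsection{Idea of the proof.}
The main step is to show that $N/qN$ has nearly the largest possible entropy, for $q$ up to a power of $\min(T)$ that does not depend on $n$. Suppose not, and consider a case in which the entropy is as small as possible. By changing the base point we find that two random halves of $N/qN$ are nearly independent. A random linear combination of the two halves is again a random half, so it has no more entropy than either. This forces $N/qN$ to lie, quite often, in a fixed submodule of large index. We exclude this by a descent, which confines the annihilator of that submodule to smaller and smaller rational subspaces until Siegel's mass formula applies.

We then filter the functions on the genus by the degree of the theta series in which they first occur. A function of large degree has rapidly decaying matrix coefficients, and the entropy estimate shows that it contributes $\min(T)^{-\delta n^2}$. Functions of small degree are treated directly with the Siegel--Weil formula. They account for the error term in Theorem \ref{thm:error}.

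\subsection{Connection to existing work.}
For $n\ge 2m+3$ the local-global principle is due to Hsia, Kitaoka and Kneser \cite{HKK}. In that range Raghavan \cite{Rag} proved an asymptotic formula when the successive minima of $T$ are comparable; see also \cite{Kit,DH}. The local hypotheses of \cite{EV} were weakened in \cite{SP}, and binary forms in codimension two are treated in \cite{KWY}.

Combining an entropy bound with a spectral gap is Linnik's method, as presented in \cite{EMV}. The division into non-concentration, growth and a spectral step follows Bourgain and Gamburd \cite{BG}. The near-independence of the two halves is a finite analogue of the product structure found by Einsiedler and Katok \cite{EK}. We exploit it through the inequality of Kaimanovich and Vershik \cite{KV}, using conditionally independent copies as in \cite{Tao}. The filtration by degree is that of Rallis and of Nebe and Venkov \cite{NV}. Proposition \ref{prop:tempered} belongs to the same circle as the bounds of Duke, Howe and Li \cite{DHL}, and its proof uses Andrianov's idea of reading Hecke eigenvalues from Fourier coefficients. The unfolding in the Appendix is a relative of B\"ocherer's formula for the coefficients of Klingen Eisenstein series. We do not use Ratner's theorem or \cite{ELMW}.

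\section{Proof of Theorems \ref{thm:poly} and \ref{thm:error}}

Section \ref{basics} collects standard facts. In Section \ref{degree} we state two propositions, and in Section \ref{implies} we deduce the theorems from them. Sections \ref{reduction} and \ref{decay} reduce the first proposition to an entropy estimate, which is proved in Section \ref{entropy}. The second is proved in the Appendix.

Throughout, $c=n-m$, $R=\min(T)$, $\Delta=\det L$ and $V=L\otimes\Q$. We let $p$ be the least odd prime not dividing $\Delta$. The hyperbolic plane over $\Z_p$ is $\HH$, and $\HH(a)$ is $\HH$ with its form multiplied by $a$.

\subsection{Lattices, genera, masses.}\label{basics}
We use the following facts without comment.
\begin{itemize}
\item $\Z^n$ has at most $I^n$ subgroups, and at most $I^n$ overgroups in $\Q^n$, of index $I$.
\item A lattice of rank $n$ has at most $(2M+1)^n$ vectors of length at most $M$.
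\item Any real lattice of rank $n$ has a basis whose lengths have product at most $n^{O(n)}$ times the covolume. Its covering radius, multiplied by the length of a shortest dual vector, is $n^{O(1)}$ \cite{LLS}.
\item Consequently $|\OO(L)|$ and the number of classes in $\gen$ are at most $(n\Delta)^{O(n^2)}$.
\item (Witt's theorem.) Any isometry between two direct summands of a unimodular $\Z_p$-lattice extends to the whole lattice.
\end{itemize}

Fix representatives in $V$ for the classes of $\gen$. From now on $L$ may denote any of them. Put $\mass(S)=\sum_L r(L,S)/|\OO(L)|$.

\begin{lemma}\label{lem:mass}
Let $S$ be locally representable of rank $j$, and suppose that $S^*/S$ is generated by $n-j-6$ elements. Then $\mass(S)/(\det S)^{(n-j-1)/2}$ and its inverse are at most $(n\Delta)^{O(n^2)}$.
\end{lemma}

\begin{proof}
By Siegel's formula the ratio is, up to such a factor, the product of the primitive local densities. For $\ell\nmid2\Delta$ the density is computed modulo $\ell$. Counting embeddings one vector at a time, with the radical last, gives $j$ factors $1+O(\ell^{-2})$. For $\ell\mid2\Delta$, the differential of the Gram map at a primitive embedding has cokernel killed by $2\Delta$. By Hensel's lemma the density is then computed modulo the $\ell$-part of $(2\Delta)^{O(1)}$, where the number of solutions is at least $1$.
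\end{proof}

Let $\PP$ be the probability measure on pairs $(L,X)$, with $X:T\to L$ a primitive embedding, that gives each pair the weight $1/(|\OO(L)|\mass(T))$. Let $\mu_T$ be the law of $L$. We use the measure proportional to $1/|\OO(L)|$ to define inner products and $\|\cdot\|_2$ for functions on $\gen$. The density of $\mu_T$ with respect to it is $r(L,T)/r(\gen,T)$.

We write $N$ for the orthogonal complement of $XT_p$ in $L_p=L\otimes\Z_p$.

\begin{lemma}\label{lem:base}
Suppose that $T_p$ is unimodular. Choose $(L,X)$ according to $\PP$, and choose an integral $\Z_p$-lattice $N'\subset N\otimes\Q_p$ uniformly from a given $\OO(N)$-orbit. Let $\Lambda$ agree with $L$ away from $p$, and with $XT_p\oplus N'$ at $p$. Then the law of the isomorphism class of $(\Lambda,X)$ depends only on the isometry class of $N'$.
\end{lemma}

\begin{proof}
The class of a triple $(L,X,\Lambda)$ has probability inversely proportional to the order of its automorphism group. Which pairs $(\Lambda,X)$ occur depends only on the class of $N'$. Each of them is completed to a triple by the same number of lattices $L$, since this is a local count. So the probability of the class of $(\Lambda,X)$ is also inversely proportional to the order of its automorphism group.
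\end{proof}

\subsection{The degree of a function on the genus.}\label{degree}
Let $\Phi$ be a Schwartz function on $V(\A_f)^j$ that is invariant under the stabilizer of $L$ in $\OO_V(\A_f)$. For $g\in\OO_V(\A_f)$ and $\tau$ in the Siegel half space of degree $j$, put
\[
\theta_\Phi(gL,\tau)=\sum_{x\in V^j}\Phi(g^{-1}x)\,e^{\pi i\tr(\langle x,x\rangle\tau)}.
\]
This is a modular form of weight $n/2$. Its translates under $\Sp_{2j}(\Z)$, or under the double cover, are given by the Weil representation.

Let $\cS_0,\dots,\cS_n$ be the smallest spaces of such functions for which $\cS_j$ contains the characteristic function of $(L\otimes\hat\Z)^j$, is stable under $\Sp_{2j}(\Z)$, and is carried into $\cS_{j-1}$ by setting the last vector equal to zero. They have finite dimension. If $L$ is unimodular, $\cS_j$ is just the span of the translates of that characteristic function. (For odd $L$ these are the theta series with even characteristics.)

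Let $\Theta_j$ be the span of the functions $\theta_\Phi(\cdot,\tau)$ on $\gen$, for $\Phi\in\cS_i$ and $i\le j$. Thus $\Theta_0$ consists of the constants. Let $\cU_j$ be the orthogonal complement of $\Theta_{j-1}$ in $\Theta_j$. If $0\neq\varphi\in\cU_j$, the averages $\theta_\Phi(\varphi)$ of $\varphi(L)\theta_\Phi(L,\tau)$ over $\gen$, for $\Phi\in\cS_j$, are cusp forms, and they do not all vanish. By M\"obius inversion $r(\cdot,T)\in\Theta_m$, so $\mu_T$ annihilates $\Theta_m^\perp$.

In the next two propositions $T$ is as in Theorem \ref{thm:error}, $n$ is large in terms of $\varepsilon$, and $j_0=\lfloor\varepsilon n/40\rfloor$.

\begin{prop}\label{prop:high}
There are $\delta,C>0$, depending only on $\varepsilon$, such that if $R\ge(n\Delta)^C$ and $\varphi\perp\Theta_{j_0}$, then $|\mu_T(\varphi)|\le R^{-\delta n^2}\|\varphi\|_2$.
\end{prop}

\begin{prop}\label{prop:low}
Let $1\le j\le j_0$ and $\varphi\in\cU_j$.
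\begin{enumerate}
\item We have $\mu_T(\varphi)\ll_\varphi R^{4-n/4}+R^{4-c/2}$.
\item If $L$ is unimodular and $R\ge n^C$ for a large absolute constant $C$, then
\[
\|\varphi\|_\infty\le n^{O(jn)}\|\varphi\|_2,\qquad |\mu_T(\varphi)|\le n^{O(jn)}R^{-jc/10}\|\varphi\|_2.
\]
\end{enumerate}
\end{prop}

\subsection{Propositions \ref{prop:high} and \ref{prop:low} imply the theorems.}\label{implies}
Let $\varphi$ be the function of mean one supported on the class of $L$, so that $\mu_T(\varphi)=r(L,T)/r(\gen,T)$. Write
\[
\varphi=1+\varphi_1+\dots+\varphi_{j_0}+\varphi',\qquad \varphi_j\in\cU_j,\quad\varphi'\perp\Theta_{j_0}.
\]
Theorem \ref{thm:error} follows as soon as $\delta n\ge1$.

Suppose that $L$ is unimodular. Then $\|\varphi'\|_2\le\|\varphi\|_2\le n^{O(n^2)}$. Also $\|\varphi_j\|_2^2=\varphi_j(L)\le n^{O(jn)}\|\varphi_j\|_2$. Hence
\[
|\mu_T(\varphi)-1|\le\sum_{j=1}^{j_0}n^{O(jn)}R^{-jc/10}+n^{O(n^2)}R^{-\delta n^2},
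\]
which is at most $R^{-c/30}$ when $n_0$ and $C$ are large. This gives Theorem \ref{thm:poly}. \qed

\subsection{Reduction of Proposition \ref{prop:high} to an entropy estimate.}\label{reduction}
Call a locally representable lattice $T$ \emph{good} if $T_p$ is unimodular, $N\cong\HH^{2s}$ for some $s$, and $T^*/T$ is generated by seven elements.

\begin{lemma}\label{lem:good}
Let $T$ be as in Theorem \ref{thm:error}. Then $\mu_T$ is a limit of convex combinations of measures $\mu_{T^+}$, where $T^+$ is good, has rank at most $m+6$, and has minimum $R$.
\end{lemma}

\begin{proof}
As $\det T$ is squarefree, $N$ has a unimodular summand of rank at least $c-1$. It therefore has a summand $\HH^{2s}$ with $e=c-4s\le6$. For each $(L,X)$, consider the primitive $e$-tuples in $L/XT$ that lie in the dilate by $B$ of a fixed small neighbourhood of the orthonormal tuples, and whose preimage $T^+\subset L$ has complement $\HH^{2s}$ at $p$.

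The covolume of $L/XT$ does not depend on $(L,X)$. By Witt's theorem, neither does the density of the condition at $p$, and this density is positive. So the number of tuples has an asymptotic, as $B\to\infty$, that is independent of $(L,X)$. Each $T^+$ is good, and has minimum $R$ for large $B$. The conditions depend only on the abstract extension $T\subset T^+$ with its basis of $T^+/T$. Grouping the tuples by this extension proves the lemma.
\end{proof}

Let $T$ be good. For a sublattice $\Lambda\subset L$ of $p$-power index, put
\[
\pi(\Lambda)=r(\Lambda,T)/\mass(T).
\]
For a power $q$ of $p$, the probability of a given value of $(L,N/qN)$ is $\pi(XT+qL)/|\OO(L)|$. There are about $q^{mc}$ conceivable values. The following is our main technical result.

\begin{prop}\label{prop:entropy}
For all $\varepsilon,\eta>0$ there is $C$ with the following property. Let $n\ge C$, let $T$ be good with $c\ge\varepsilon n$, and let $q$ be a power of $p$ with $(pn\Delta)^C\le q\le R^{1/C}$. Then
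\[
\PP\big(\pi(XT+qL)>q^{-(m-\eta n)c}\big)\le q^{-n^2/C}.
\]
\end{prop}

We also need a spectral input. Put $\varepsilon_1=\varepsilon/40$ and $r=\lfloor\varepsilon_1^2n/100\rfloor$. Let $G_r\subset\OO(V_p)$ be the special orthogonal group of the subspace spanned by a summand $\HH^r$ of $L_p$. We regard functions on $\gen$ as vectors in $L^2(\OO_V(\Q)\backslash\OO_V(\A_f))$.

\begin{prop}\label{prop:tempered}
If $\varphi$ lies in the sum of the $\cU_j$ with $j_0<j\le(1-\varepsilon)n$, then $h\mapsto\langle h\varphi,\varphi\rangle$ is square integrable on $G_r$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:high}]
We may project $\varphi$ to $\Theta_m$, so that Proposition \ref{prop:tempered} applies. By Lemma \ref{lem:good} we may then assume that $T$ is good, with $c\ge\varepsilon n/2$. Apply Proposition \ref{prop:entropy} with $\eta=10^{-5}\varepsilon_1^4$, taking for $q=p^k$ the largest power it allows.

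Fix one pair $(L,X)$, and choose $\HH^r$ inside $N$. Let $a\in G_r$ act by $q^{-1}$ and $q$ on two complementary Lagrangians of $\HH^r$. Let $\psi$ be the average of $ha\varphi$ over $h\in\OO(N)$. By Proposition \ref{prop:tempered}, $\varphi$ generates a tempered representation of $G_r$. Therefore \cite{CHH}
\[
\|\psi\|_2\le\Xi(a)\|\varphi\|_2\le(2k+1)^{r^2}q^{-r(r-1)/2}\|\varphi\|_2 .
\]
Here $\Xi$ is the Harish-Chandra function of $G_r$. We have used the bound $\Xi(p^\lambda)\le p^{-\langle\rho,\lambda\rangle}\dim V_\lambda$, where $V_\lambda$ is the representation of the dual group with highest weight $\lambda$. This bound follows from the positivity in the Kato--Lusztig formula \cite[\S4]{Gross}.

The function $\psi$ depends only on the pair $(L,N/qN)$. Indeed, it is the average of $\varphi$ over those lattices $L'\supset XT+qL$ of the genus for which $L/(L\cap L')\cong(\Z/q)^r$. By Lemma \ref{lem:base}, $\mu_T(\varphi)=\EE\,\psi(L,N/qN)$.

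Under Haar measure, each pair $(L,N/qN)$ has probability at least $(pn\Delta)^{-O(n^2)}q^{-mc}$. Outside the exceptional set of Proposition \ref{prop:entropy} we can thus compare $\PP$ with Haar measure, and we obtain
\[
|\mu_T(\varphi)|\le q^{-n^2/C}\|\varphi\|_\infty+(pn\Delta)^{O(n^2)}q^{\eta n^2}\|\psi\|_2 .
\]
Since $\|\varphi\|_\infty\le(n\Delta)^{O(n^2)}\|\varphi\|_2$ and $\eta n^2\le r^2/4$, the proposition follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tempered}.}\label{decay}
In this subsection, constants may depend on everything except $h$. The Hecke algebra of $\OO(V_p)$ preserves each $\Theta_j$; this is Eichler's commutation relation, and it is also visible from \eqref{eq:hecke} below. So we may assume that $\varphi\in\cU_j$ is an eigenfunction. Let $\lambda(h)$ be its eigenvalue for the average over the lattices $L'$ in the same position relative to $L$ as $hL$.

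The group $B=(L+L')/L$ has at most $r$ generators. Let $b$ be its order. At most $b^{4r}$ lattices $hL$, with $h\in G_r$, give any one value of $b$. It is therefore enough to prove that $\lambda(h)\ll b^{-3r}$.

\emph{A relation between Fourier coefficients.} Some $\theta_\Phi(\varphi)$ has a nonzero Fourier coefficient, and its index is positive definite. The $p$-component of $\Phi$ is the characteristic function of $L_p^j$. Let $\Phi^p$ be the rest. By inclusion-exclusion, the same is true when we count only tuples that are primitive at $p$. Regard such an index as a rational quadratic lattice $S$, integral at $p$.

Let $S'\subset S\otimes\Q$ agree with $S$ away from $p$. Consider the pairs $(L,x)$, where $x:S\otimes\Q\to V$ is an isometric embedding that takes $S'_p$ primitively into $L_p$. Define
\[
u(S')=\Big(\sum_{(L,x)}\frac{\varphi(L)\Phi^p(x)}{|\OO(L)|}\Big)\Big/\Big(\sum_{(L,x)}\frac{|\Phi^p(x)|}{|\OO(L)|}\Big),
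\]
where $\Phi^p$ is transported to $L$. Thus $u(S)\ne0$. By Siegel's formula, the denominator is $\asymp(\det S')^{(n-j-1)/2}$ when it is nonzero.

The numerator is the Fourier coefficient, at a Gram matrix of $S'$, of one of finitely many cusp forms of weight $n/2$. Indeed, $\cS_j$ is stable under $\GL_j(\hat\Z)$, and primitivity at $p$ is imposed by a finite combination of rational translates. By the Rankin--Selberg bound, the squares of the numerators, summed over the isometry classes of determinant $\ll b^2$, are $\ll b^n$.

Now take $(L,x)$ for $S$, identify $S$ with its image, and move to a random $L'$. Let $S'$ be given at $p$ by $(S\otimes\Q_p)\cap L'_p$. Witt's theorem and the double count of Lemma \ref{lem:base} give
\begin{equation}\label{eq:hecke}
\lambda(h)\,u(S)=\EE\,u(S').
\end{equation}

\emph{The law of $S'$.} View $B$ as a fixed group with a random embedding in $V_p/L_p$. The embedding is given by at most $r$ mutually orthogonal isotropic vectors. Choosing them in decreasing order of their denominators, we see that it is uniformly distributed on $\gg b^{n-r}$ of the $b^n$ homomorphisms. So its law is $\ll b^r$ times the uniform law.

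Put $S''=S\cap S'$. This is the annihilator of the image of $B$ in $\Hom(S_p,\Q_p/\Z_p)$. The group $S'/S''$ embeds in the kernel of $B\to(L_p/S_p)\otimes\Q_p/\Z_p$. Under the uniform law, these two maps from $B$ kill a given subgroup $E$ with probabilities $|E|^{-j}$ and $|E|^{-(n-j)}$. Both $j$ and $n-j$ are at least $\varepsilon_1n$. With $J=b^{\varepsilon_1/10}$, it follows that
\[
b/J\le[S:S'']\le b,\qquad [S':S'']\le J
\]
outside an event of probability $\ll b^rJ^{r-\varepsilon_1n}\ll b^{-3r}$. That event contributes acceptably to \eqref{eq:hecke}, since $u$ is bounded. We discard it, so that $b^2J^{-4}\ll\det S'\ll b^2$.

A given $S''$ occurs with probability $\ll b^{2r-j}$. The isometry class of $S'$ leaves at most $J^n$ classes for $S''$. Each of these is realized by $\ll b^{2r}$ sublattices of $S$, because $S/S''$ is a subgroup with $r$ generators of the $p$-adic discriminant group of $S''$, which has order $\ll b^2$. Hence
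\[
\EE|u(S')|^2\ll b^{4r-j}J^n\cdot b^n\cdot(b^2J^{-4})^{-(n-j-1)}\le b^{4r+2-(n-j)}J^{5n}\le b^{4r+2-\varepsilon_1n/2}.
\]
This is $\ll b^{-6r}$, and \eqref{eq:hecke} finishes the proof. \qed

\section{The entropy of the orthogonal complement}\label{entropy}

In this section we prove Proposition \ref{prop:entropy}. No modular forms are used.

\subsection{Conventions.}
We argue by contradiction, so all our objects depend on an index that tends to infinity. We pass to subsequences freely. A sequence of data $(\gen,T,q)$ is \emph{admissible} if $T$ is good, $n\to\infty$, $c/n$ tends to a positive limit, and
\[
pn\Delta=q^{o(1)},\qquad q=R^{o(1)}.
\]
We write $\Omega(x)$ for a quantity bounded below by a positive constant times $x$. An event is \emph{negligible} if its probability is at most $q^{-\Omega(n^2)}$, and \emph{substantial} if its probability is at least $q^{-o(n^2)}$. We must show that the event in Proposition \ref{prop:entropy} is not substantial along any admissible sequence. We abbreviate $L/qL$ to $L/q$, and similarly for other modules.

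\subsection{A few short vectors.}
The next lemma is the only place in this section where the minimum of $T$ is used.

\begin{lemma}\label{lem:few}
Let $q_1\le q$ be a power of $p$ with $pn\Delta=q_1^{o(1)}$. Let $Z\subset L$ have a basis $v_1,\dots,v_z$, where $z\le c/10$ and $|v_i|\le M=q_1^{o(1)}$. For $X:T\to L$, let $d(X)$ be the order of the kernel of $Z/q_1\to L/(XT+q_1L)$. Then, for each fixed $\beta>0$, the set of $X$ with $d(X)\ge q_1^{\beta n}$ has probability at most $q_1^{-\Omega(n^2)}$.
\end{lemma}

\begin{proof}
Fix a subset $v'$ of the basis, with $z'$ elements. If it is independent modulo $XT$, let $T^+$ be the saturation of $XT+\Z v'$ in $L$, and let $\iota$ be the index. We claim that
\begin{equation}\label{eq:index}
\PP(v'\text{ is independent and }\iota\ge J)\le q_1^{o(n^2)}J^{-c/2}.
\end{equation}

Put $D=\det T$. The abstract lattice $T+\Z v'$ is determined by the Gram matrix of $v'$ and by the projections of its members to $T^*$. The covering radius of $T^*$ is $n^{O(1)}$, so there are at most $q_1^{o(n^2)}D^{z'/2}$ possibilities for it. Given $\iota$, there are at most $\iota^{z'}$ possibilities for $T^+/T$. The lattice $T^+$ is then determined by a homomorphism $T^+/T\to T^*/T$ that is already known on $\Z v'$, and there are at most $\iota^7$ of these.

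By Lemma \ref{lem:mass}, each possibility occurs with probability at most
\[
\frac{\mass(T^+)}{\mass(T)}\le q_1^{o(n^2)}\frac{(DM^{2z'}\iota^{-2})^{(c-z'-1)/2}}{D^{(c-1)/2}}\le q_1^{o(n^2)}D^{-z'/2}\iota^{-(c-z'-1)}.
\]
Summing over $\iota\ge J$ gives \eqref{eq:index}. As there are only $2^z$ subsets, it remains to show that $d(X)\ge q_1^{\beta n}$ forces $\iota\ge q_1^{\Omega(n)}$ for one of them.

Let $j$ be the rank of $Z_0=Z\cap XT$. If $j<\beta n/2$, take any independent $v'$ with $z-j$ elements. The kernel meets $\Z v'/q_1$ in a group of order at least $q_1^{\beta n/2}$, and this order is at most $\iota$.

Suppose that $j\ge\beta n/2$. By Minkowski's theorem, $\covol(Z_0)\ge(R/n)^{j/2}$. So some Pl\"ucker coordinate of $Z_0$ in the basis $v_i$ has size at least $2^{-z}(R/nM^2)^{j/2}\ge q_1^{\Omega(n)}$. Let $v'$ be the complementary subset. That coordinate equals $\pm[Z:Z_0+\Z v']$, and this index is at most $\iota$.
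\end{proof}

\subsection{Non-concentration.}

\begin{lemma}\label{lem:nonconc}
There is no admissible sequence with a lattice $L$ and a subgroup $E\subset L/q$ of order $q^{\Omega(n)}$ for which $\cX=\{X:T\to L\mid E\subset XT/q\}$ is substantial.
\end{lemma}

\begin{proof}
Suppose that there is one. We keep track of a primitive sublattice $Z\subset L$ with $\covol(Z)=q^{o(n)}$ and $E\subset Z/q$. Initially $Z=L$. Such a $Z$ has a basis in which all but $o(n)$ vectors have length $q^{o(1)}$. If $Z$ has rank at most $c/10$, we intersect $E$ with the span of these vectors and contradict Lemma \ref{lem:few}. So it suffices to show that, if the rank exceeds $c/10$, we can change $Z$ and $E$ so as to lower the rank by at least
\[
j=\lfloor tc/10n\rfloor=\Omega(n),\qquad\text{where }t=\lfloor c/40\rfloor .
\]

Take $2t$ basis vectors $v_1,\dots,v_{2t}$ of $Z$ of length at most $M=q^{o(1)}$. Choose a power $q_1=q^{o(1)}$ of $p$ so large that
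\[
Mpn\Delta=q_1^{o(1)},\qquad \PP(\cX)\ge q_1^{-o(n^2)}.
\]
Apply Lemma \ref{lem:few} to $v_1,\dots,v_{2t}$. After discarding at most half of $\cX$, we may assume that $d(X)\le q_1^{o(n)}$ for all $X\in\cX$.

\emph{Step 1: neighbours.} Let $X\in\cX$. Choose direct summands $P_0\subset P$ of $N$, of ranks $t$ and $2t$, that contain the projections of $v_1,\dots,v_t$ and of $v_1,\dots,v_{2t}$ respectively. Fix a basis of $P/P_0$. Consider the tuples $u_1,\dots,u_t$ in $N$ that span a totally isotropic module, are orthogonal to $P_0$, and are dual to this basis.

There are at least $(q_1/p)^{t(c-4t)}$ such tuples modulo $q_1$. Indeed, by Witt's theorem $P$ lies in a summand $\HH^{2t}$ of $N$ as a complement to a Lagrangian, and that Lagrangian contains one such tuple. By Hensel's lemma we may add arbitrary vectors of $p(\HH^{2t})^\perp$ and restore isotropy by corrections in $P^\perp\cap\HH^{2t}$.

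Pick one tuple from each class modulo $q_1$. Define $L'$ by changing $L$ at $p$ to
\[
L'_p=\{v\in L_p:\langle v,u_i\rangle\equiv0\bmod q_1\text{ for all }i\}+\textstyle\sum_i\Z_p\,q_1^{-1}u_i .
\]
These lattices are distinct. They belong to the genus and contain $XT$ and $v_1,\dots,v_t$. We have $(L+L')/L'\cong(\Z/q_1)^t$, and the image of $Z$ in this group has index at most $d(X)$.

\emph{Step 2: collisions.} Let $W$ be the number of pairs $(X,L')$. The number of isomorphism classes of data $(L',X,v_1,\dots,v_t)$ is at most $\mass(T)q_1^{o(n^2)}$, and hence at most $|\cX|q_1^{o(n^2)}$. By Cauchy--Schwarz there are at least
\[
Wq_1^{0.9tc-o(n^2)}
\]
ways to choose two pairs $(X,L')$ and $(\tilde X,\tilde L')$ with isomorphic data. For each such collision choose $\gamma\in\OO(V)$ with
\[
\gamma\tilde L'=L',\qquad\gamma\tilde X=X,\qquad\gamma v_i=v_i\quad(i\le t).
\]
The triple $(X,L',\gamma)$ determines the collision. Also $q_1^2\gamma L\subset L$.

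Let $Z^\gamma$ be the sublattice of $Z$ fixed by $\gamma$. Call the collision \emph{bad} if $Z^\gamma$ has corank less than $j$ in $Z$. We count the bad collisions with given $(X,L')$. The image of $Z^\gamma$ in $V/L'$ has index at most $q_1^{j+o(n)}$ in $(L+L')/L'$. It also lies in $(\gamma L+L')/L'$, which has the same order as $(L+L')/L'$. So there are at most $q_1^{2nj+o(n^2)}$ possibilities for $\gamma L+L'$.

By duality at $p$, this sum determines $\gamma L\cap L'$. The quotient of the two is $(\Z/q_1)^{2t}$, and in it $\gamma L$ is a complement to $L'$. This leaves at most $q_1^{t^2}$ possibilities for $\gamma L$, and then $|\OO(L)|$ for $\gamma$. Since $2nj+t^2\le tc/4$, at least $W$ collisions are not bad.

There are only $q_1^{O(n^2)}$ isometries with $q_1^2\gamma L\subset L$, and only $q_1^{O(n^2)}$ lattices $L'$ for each $X$. As $q_1=q^{o(1)}$, there is a single $\gamma$, coming from a collision that is not bad, for which
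\[
\cX'=\{X\in\cX:\gamma^{-1}X\in\cX\}
\]
is substantial.

\emph{Step 3: descent.} Put $\alpha=q_1^2(\gamma-1)$. This is an endomorphism of $L$ of norm $q^{o(1)}$. For $X\in\cX'$, both $E$ and $\alpha E$ lie in $XT/q$.

The lattices $\alpha Z$ and $Z^\gamma$ are integral, so their covolumes are at least $1$. The product of these covolumes is at most $(2q_1^2)^n\covol(Z)=q^{o(n)}$. Hence $Z^\gamma$ and the saturation $Z'$ of $\alpha Z$ have covolume $q^{o(n)}$, and $[Z':\alpha Z]=q^{o(n)}$. In particular $Z^\gamma/q$ has index $q^{o(n)}$ in the kernel of $\alpha:Z/q\to L/q$.

It follows that either $\alpha E\subset Z'/q$ or $E\cap(Z^\gamma/q)$ has order $q^{\Omega(n)}$. In the first case the rank has dropped by at least $t$, and in the second by at least $j$.
\end{proof}

\subsection{Tame laws.}
We shall enlarge $\PP$ by making further uniform random choices inside $N/q$ or $N/q^2$. Another law on the same objects is \emph{tame} if its relative entropy with respect to $\PP$ is $o(n^2\log q)$. From now on $o$ alone means $o(n^2\log q)$, and $H$ denotes Shannon entropy. Since $H(L)=o$, we condition all entropies on $L$ without saying so.

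A negligible event has probability $o(1)$ under a tame law. Conditioning $\PP$ on a substantial event gives a tame law. By the chain rule, a tame law stays tame when we repeat one of the choices conditionally independently.

We regard $L/q$ as a subgroup of $L/q^2$ by multiplication by $q$. For $A\subset L/q^2$, let $L_A\subset L$ be its annihilator. Then $A\subset N/q^2$ if and only if $XT\subset L_A$. For a random $A$, put
\[
\II(A)=-\EE\log\pi(L_A).
\]

Each object $\omega$ that we choose will have a number $\nu$ of possible values that is independent of $(L,X)$. It will generate a subgroup $A(\omega)$, and it will be a possible value for $(L,X)$ exactly when $A(\omega)\subset N/q^2$. Thus $\PP(L,\omega)=\pi(L_{A(\omega)})/(\nu|\OO(L)|)$. Taking logarithms, we get for every tame law
\begin{equation}\label{eq:info}
\II(A(\omega))=H(\omega)-\log\nu+o .
\end{equation}

Recall that $c=4s$. A \emph{half} of $N/q$ or $N/q^2$ is a submodule isometric to the reduction of $\HH^s$. A \emph{Lagrangian} is a free totally isotropic submodule of half the rank.

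\begin{lemma}\label{lem:general}
Consider the span of $c$ independent uniform vectors of $N/q$, or of two independent uniform halves of $N/q^2$, or of two independent uniform Lagrangians of $\HH^s/q^2$. For each fixed $\beta>0$, the event that the span has index at least $q^{\beta n}$ is negligible.
\end{lemma}

\begin{proof}
A subgroup of $(\Z/q^2)^n$ of order at least $q^{\beta n}$ contains $(\Z/q')^i$ with $q'=q^{\Omega(1)}$ and $i=\Omega(n)$. We ignore factors $p^{O(n^2)}$.

In the first case the index is the order of the kernel of a random $c\times c$ matrix. There are $q'^{\,i(c-i)}$ subgroups $(\Z/q')^i$, and each is killed with probability $q'^{\,-ic}$. This gives the bound $q'^{\,-i^2}$. The second case follows, because $2s$ random vectors span a half with probability at least $p^{-n^2}$.

In the third case the index is the order of the intersection. There are $q'^{\,i(2s-i)-i(i+1)/2}$ free isotropic modules of rank $i$ modulo $q'$. They form one orbit, and a Lagrangian contains $q'^{\,i(s-i)}$ of them. This gives the bound $q'^{\,-i(i-1)/2}$.
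\end{proof}

We use this as follows. If a subgroup of $L/q^2$ has index $q^{o(n)}$ in another with probability $1-o(1)$, then the entropy of the larger one, given the smaller, is $o$.

\subsection{An extremal law and its halves.}
Suppose that Proposition \ref{prop:entropy} fails along an admissible sequence with $c/n\to\sigma$. Let $w$ be the infimum of
\[
\liminf\frac{\II(N/q)}{cn\log q}
\]
over all admissible sequences with $c/n\to\sigma$ and all tame laws. Conditioning on the event of Proposition \ref{prop:entropy} shows that $0\le w<1-\sigma$. By a diagonal argument the infimum is attained. Fix a sequence that attains it, and put $\mathsf w=wcn\log q$. The sequence stays admissible when $q$ is replaced by $q^2$. Hence every tame law satisfies
\begin{equation}\label{eq:extremal}
\II(N/q)\ge\mathsf w-o,\qquad \II(N/q^2)\ge2\mathsf w-o,
\end{equation}
and some tame law has $\II(N/q)=\mathsf w+o$.

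\begin{lemma}\label{lem:half}
There is a tame law of $(L,X,Y)$, with $Y$ a half of $N/q$, such that $\II(Y)\le\mathsf w/2+o$.
\end{lemma}

\begin{proof}
Let $B$ denote a Lagrangian of $N/q^2$, let $B_0\subset B$ be free of rank $s$, and let $B_0^\perp$ be its orthogonal in $N/q^2$. Let $Y$ and $Y_2$ denote halves of $N/q$ and $N/q^2$. Using a hyperbolic basis, one computes the annihilators in $N$:
\[
\begin{array}{c|c}
A&\text{annihilator of }A\text{ in }N\\ \hline
N/q\quad\text{or}\quad B&\HH(q^2)^{2s}\\
N/q+Y_2\quad\text{or}\quad B_0^\perp&\HH(q^2)^s\oplus\HH(q^4)^s\\
Y\quad\text{or}\quad B_0&\HH(q^2)^s\oplus\HH^s
\end{array}
\]
By Lemma \ref{lem:base}, the two entries of a row give the same law for the class of $(L_A,X)$ under $\PP$. So a tame law for one entry gives a tame law for the other with the same value of $\II$. To obtain it, keep the class of $(L_A,X)$ and sample everything else from the conditional law under $\PP$.

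By the first row there is a tame law of $(L,X,B)$ with $\II(B)=\mathsf w+o$. Choose $B_0\subset B$ uniformly. Let $B'$ be a conditionally independent copy of $B$ given $(L,X,B_0)$. By Lemma \ref{lem:general}, applied in $B_0^\perp/B_0$, and by submodularity,
\[
H(B_0,B,B',B_0^\perp)\le H(B_0,B,B')+o\le2H(B_0,B)-H(B_0)+o.
\]
When we substitute \eqref{eq:info}, the terms $\log\nu$ cancel. We obtain
\begin{equation}\label{eq:first}
\II(B_0^\perp)+\II(B_0)\le2\mathsf w+o .
\end{equation}

By the second row there is a tame law of $(L,X,Y_2)$ with $\II(N/q+Y_2)=\II(B_0^\perp)$. Let $Y_2'$ be a conditionally independent copy of $Y_2$ given $(L,X)$. In the same way,
\[
H(N/q^2,Y_2,Y_2')\le2H(N/q,Y_2)-H(N/q)+o.
\]
Thus $2\II(B_0^\perp)\ge\II(N/q^2)+\II(N/q)-o\ge3\mathsf w-o$, by \eqref{eq:extremal}. Now \eqref{eq:first} gives $\II(B_0)\le\mathsf w/2+o$, and we conclude by the third row.
\end{proof}

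\subsection{Conclusion of the proof of Proposition \ref{prop:entropy}.}
Put $h=c/2$ and $d=w+\sigma<1$. Take the law of Lemma \ref{lem:half}, and let $y$ be a uniform basis of $Y$. The law of $(L,X,y)$ is tame with respect to a uniform choice of $y\in(N/q)^h$. By \eqref{eq:info},
\begin{equation}\label{eq:Hy}
H(y)\le dhn\log q+o .
\end{equation}

\emph{Near-independence.} Let $z$ be a conditionally independent copy of $y$ given $(L,X)$. Let $z'$ be a conditionally independent copy of $z$ given $L$, $X$, $y$ and the coset $z+Y^h$. Choose an $h\times h$ matrix $\xi$ over $\Z/q$ uniformly, subject to $z'=z+y\xi$. By the chain rule, the law of $(L,X,y,z,\xi)$ is tame with respect to independent uniform choices of $y$, $z$ and $\xi$. The tuples $y$, $z$ and $z+y\xi$ have the same entropy.

By Lemma \ref{lem:general}, \eqref{eq:info} and \eqref{eq:extremal},
\[
H(y,z)\ge H(N/q,y,z)-o\ge\mathsf w+c^2\log q-o=2dhn\log q-o.
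\]
Comparing with \eqref{eq:Hy}, we see that the mutual information of $y$ and $z$ is $o$. By tameness, $H(\xi\mid y,z)$ is within $o$ of its largest possible value. So the mutual information of $z$ and $(y,\xi)$ is also $o$.

\emph{Long sums.} Fix an integer $K$. Take conditionally independent copies $(y_i,\xi_i)$ of $(y,\xi)$, for $1\le i\le K$, given only $(L,z)$. Put $x_i=y_i\xi_i$ and $\Sigma_i=x_1+\dots+x_i$, which lie in $(L/q)^h$. The sum of the entropies of $z,x_1,\dots,x_K$ exceeds their joint entropy by $o$.

Each of $(z+x_i,\Sigma_{i-1})$ and $(z+\Sigma_{i-1},x_i)$ determines $z+\Sigma_i$, and together they determine $(z,\Sigma_{i-1},x_i)$. By submodularity,
\[
H(z+\Sigma_i)+H(z,\Sigma_{i-1},x_i)\le H(z+x_i)+H(\Sigma_{i-1})+H(z+\Sigma_{i-1})+H(x_i).
\]
Since $H(z+x_i)=H(z)$, this gives $H(z+\Sigma_i)\le H(z+\Sigma_{i-1})+o$. Therefore
\[
H(z+\Sigma_K)\le dhn\log q+o.
\]

Let $U\subset L/q$ be spanned by all the vectors in $y_1,\dots,y_K$. Given $z$ and the $y_i$, the entropy of $(\xi_1,\dots,\xi_K)$ is within $o$ of its largest possible value, and $\Sigma_K$ is its image under a homomorphism onto $U^h$. So $H(z+\Sigma_K)\ge h\,\EE\log|U|-o$. Fix $d'$ with $d<d'<1$. By Markov's inequality, $|U|\le q^{d'n}$ with a probability that is bounded below independently of $K$.

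\emph{A fixed submodule.} There are at most $q^{n^2}$ submodules of $L/q$, and the $y_i$ are independent given $z$. Hence, for some $i$, the mutual information of $U$ and $y_i$ given $z$ is at most $(n^2\log q)/K$. The mutual information of $(U,z)$ and $y_i$ exceeds this by at most $o$.

The law of $(L,y_i)$ is tame. So there is a value of $(L,U,z)$, with $|U|\le q^{d'n}$, for which the conditional law of $(L,y_i)$ has relative entropy $O(n^2\log q)/K$ with respect to $\PP$. This conditional law is supported on $\{L\}\times U^h$. Hence that set has $\PP$-probability at least $q^{-O(n^2/K)}$. Letting $K$ tend slowly to infinity, we find fixed $L$ and $U$, with $|U|\le q^{d'n}$, such that the event $y\in U^h$ is substantial.

Given $X$, this event has probability $[U+N/q:U]^{-h}$. So $[U+N/q:U]=q^{o(n)}$ for a substantial set of $X$. For these $X$, the group
\[
E=(U+N/q)^\perp=U^\perp\cap(XT/q)
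\]
has index $q^{o(n)}$ in $U^\perp$. It therefore takes only $q^{o(n^2)}$ values, and one of them occurs for a substantial set of $X$. Since $|U^\perp|\ge q^{(1-d')n}$, this contradicts Lemma \ref{lem:nonconc}. \qed

\section{Extensions and problems}\label{problems}

Proposition \ref{prop:high} contains an estimate for Fourier coefficients of the kind hoped for in \cite{EV}. Let $\varepsilon n\le m\le(1-\varepsilon)n$ and $\varphi\in\cU_m$. At lattices of squarefree determinant, the primitive Fourier coefficients of the cuspidal theta series attached to $\varphi$ are
\[
\ll_\varphi(\det T)^{(n-m-1)/2}\min(T)^{-\delta n^2}.
\]
When the successive minima of $T$ are comparable, this saves a power of $\det T$ over the Eisenstein coefficient, with exponent proportional to $n$.

Several questions remain.
\begin{enumerate}
\item \emph{The second error term.} Let $T$ be diagonal with entries $R+e_1,\dots,R+e_m$, where the $e_i$ are bounded. Then the theta series of $T$ attains the bound of Lemma \ref{lem:theta} near $1/R+i/R^2$. This suggests that a term of size about $R^{-(n-m)/2}$ is really present in Theorem \ref{thm:error}. We have not ruled out cancellation.

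\item \emph{Bounded codimension.} Section \ref{entropy} uses $c\ge\varepsilon n$ throughout. It would be very interesting to know whether there is a rate independent of $n$ when $c$ is fixed.

\item \emph{Other genera.} Proposition \ref{prop:high} is uniform in $\Delta$. To prove Theorem \ref{thm:poly} for all lattices, with threshold $(n\Delta)^C$, one would need a uniform version of \eqref{eq:rallis} at the primes dividing $\Delta$.
\end{enumerate}

\appendix
\section{Functions of small degree}

We now prove Proposition \ref{prop:low}. We write $A\preceq B$ to mean $A\ll_\varphi B$ in part (1), and $A\le n^{O(jn)}B$ in part (2).

Write $Y=\operatorname{Im}\tau$, and let $\mathfrak F$ be Siegel's fundamental domain. On $\mathfrak F$ the form $Y$ has minimum at least $\sqrt3/2$. The invariant volume of $\mathfrak F$ is $n^{O(j^2)}$. For a form $F$ of weight $\kappa$, put $F^\natural=|F|(\det Y)^{\kappa/2}$ and $\|F\|_\infty=\sup F^\natural$.

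\subsection{Pointwise bounds.}

\begin{lemma}\label{lem:theta}
Let $S$ be an even lattice of rank $m\le n$. Let $\vartheta$ be the theta series of a coset of $S^j$ in $(S^*)^j$. Then $\vartheta^\natural(\gamma\tau)\le n^{O(jn)}(\det Y)^{m/4}$ for all $\gamma\in\Sp_{2j}(\Z)$ and $\tau\in\mathfrak F$.
\end{lemma}

\begin{proof}
The characteristic function of the coset is a joint eigenvector for a maximal abelian subgroup of the finite Heisenberg group. The same is true of its image under $\gamma$. That image therefore has constant modulus $b^{-1/2}$ on a coset of some $\Lambda$, with $S^j\subset\Lambda\subset(S^*)^j$ and $b=[\Lambda:S^j]$, and vanishes elsewhere. So we must show that the sum of $e^{-\pi\tr(\langle x,x\rangle Y)}$ over this coset is at most $n^{O(jn)}b^{1/2}$.

Choose a basis of $\Z^j$ with $\prod Y_{ii}\le j^{O(j)}\det Y$. Let $d_i\le Y_{ii}$ be the squared Gram--Schmidt lengths. Then $\prod\max(1,d_i^{-1})\le j^{O(j)}$. Sum over one vector of $x$ at a time, and recall that a Gaussian sum over a coset is at most the sum over the lattice itself. We get the bound
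\[
\prod_{i=1}^j\sum_{v\in\Lambda_i}e^{-\pi d_i|v|^2},\qquad S\subset\Lambda_i\subset S^*,\quad\prod_i[\Lambda_i:S]=b.
\]
Any sublattice of $\Lambda_i$ pairs integrally with its intersection with $S$, so it has covolume at least $[\Lambda_i:S]^{-1/2}$. Counting points by successive minima, we find that the $i$th factor is at most $n^{O(n)}[\Lambda_i:S]^{1/2}\max(1,d_i^{-m/2})$. The lemma follows.
\end{proof}

There is an even integer $e$, independent of $T$, such that the functions in $\cS_j$ are supported on $(e^{-1}L)^j$ and are invariant under $(eL)^j$. In the unimodular case $e=2$. Taking $S=eL$ and $S=eT$, we see that Lemma \ref{lem:theta} applies, with $\preceq$, to $\theta_\Phi$ and to its partial sum over $(XT\otimes\Q)^j$.

Now let $F$ be a cusp form that is a combination of the $\theta_\Phi$. The Fourier indices $S$ of $F$ and of its translates satisfy $\tr(SY)\ge je^{-2}(\det Y)^{1/j}$. Apply the maximum principle to $\zeta\mapsto F(\operatorname{Re}\tau+iY/2+\zeta Y/2)$ on the upper half plane. It gives, for all $\gamma\in\Sp_{2j}(\Z)$,
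\begin{equation}\label{eq:cusp}
F^\natural(\gamma\tau)\le2^{jn/4}\|F\|_\infty\exp\big(-je^{-2}(\det Y)^{1/j}\big).
\end{equation}

\subsection{Lifts of cusp forms.}
For a cusp form $F$, let $\theta_\Phi^*F$ be the function on $\gen$ given by the Petersson product of $F$ with $\theta_\Phi(L,\cdot)$. Since $n>4j+2$, Rallis's inner product formula \cite{Rallis,Li} is available. It says that lifts from different degrees are orthogonal, and that
\[
\|\theta_\Phi^*F\|_2^2=\int_{\Sp_{2j}(\A)}\langle\omega(g)\Phi,\Phi\rangle\,\overline{\langle gF,F\rangle}\,dg .
\]
Here $\omega$ is the Weil representation, and $\Phi$ is given a Gaussian archimedean component. By induction on $j$, the space $\cU_j$ is spanned by the lifts of the cusp forms $\theta_\Phi(\varphi')$ with $\varphi'\in\cU_j$. So in part (1) we may assume that $\varphi=\theta_\Phi^*F$ for such a form $F$.

In part (2), let $\Phi$ be the characteristic function of $(L\otimes\hat\Z)^j$, and write $\theta=\theta_\Phi$. It is modular for a group $\Gamma$ of index at most $4^j$ in $\Sp_{2j}(\Z)$. We give the closure of $\Gamma$ volume one. The archimedean integral acts by the scalar
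\[
\int\big(\det Y\,|\det((\tau+i)/2)|^{-2}\big)^{n/2}\,d\tau,
\]
where $d\tau$ is the invariant measure. Integrating over a small ball about $\tau=i$ shows that this is at least $n^{-O(j^2)}$.

At the finite places, $\Phi$ is an eigenvector for the self-dual lattice $L\otimes\hat\Z^{2j}$ in the Heisenberg group. Hence $|\langle\omega(g)\Phi,\Phi\rangle|\le b^{-n/2}$, where $b$ is the index of $\hat\Z^{2j}\cap g\hat\Z^{2j}$ in $\hat\Z^{2j}$. When $b=1$, the coefficient vanishes unless $g$ lies in the closure of $\Gamma$. The remaining $g$ contribute at most $4^j\sum_{b\ge2}b^{4j-n/2}<1/2$ times the main term. Thus
\begin{equation}\label{eq:rallis}
\|\theta^*F\|_2\ge n^{-O(j^2)}\|F\|_2
\end{equation}
for every cusp form $F$ with the same transformation law as $\theta$.

As $\theta$ is injective on $\cU_j$, we can write $\varphi=\theta^*F$ with $F=\theta(\varphi')$ and $\|\varphi'\|_2\preceq\|\varphi\|_2$. By \eqref{eq:cusp}, the supremum of $F^\natural$ is attained at a point $\gamma\tau$ with $\tau\in\mathfrak F$ and $(\det Y)^{1/j}\le n$. Lemma \ref{lem:theta} then gives $\|F\|_\infty\preceq\|\varphi\|_2$. Integrating the product of the bounds in Lemma \ref{lem:theta} and \eqref{eq:cusp} gives $\|\varphi\|_\infty\preceq\|F\|_\infty$. This proves the first assertion of part (2).

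\subsection{Unfolding.}
It remains to bound $\mu_T(\theta_\Phi^*F)$ in terms of $\|F\|_\infty$. The measure $\mu_T$ is a convex combination of images of Haar measures on adelic quotients of $\OO((XT)^\perp)$. As $c>2j+2$, the Siegel--Weil formula \cite{Weil} applies to each of them. It expresses the average of $\theta_\Phi$ as
\[
\sum_{\gamma\in\Gamma_\infty\backslash\Sp_{2j}(\Z)}\vartheta_\gamma\,|_{n/2}\,\gamma .
\]
Here $\Gamma_\infty$ is the Siegel parabolic subgroup, and $\vartheta_\gamma$ is the partial sum of $\theta_\Phi|\gamma^{-1}$ over $(XT\otimes\Q)^j$. We pair this with $F$ and unfold. The result is the integral over $\Gamma_\infty\backslash\{\tau\}$ of a sum of $\preceq1$ terms
\[
\overline{\vartheta(\tau)}\,F_1(\tau)\,(\det Y)^{n/2-j-1}\,d(\operatorname{Re}\tau)\,dY,
\]
where $\vartheta$ is such a partial sum and $F_1$ is a translate of $F$. We split the integral at $\det Y=y_0$.

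By Lemma \ref{lem:theta} and \eqref{eq:cusp}, $|\vartheta F_1|(\det Y)^{(m+n)/4}\preceq\|F\|_\infty$ everywhere. So the region $\det Y\le y_0$ contributes
\begin{equation}\label{eq:small}
\preceq\|F\|_\infty\,y_0^{\,c/4-(j+1)/2}.
\end{equation}

In the other region we integrate first over $\operatorname{Re}\tau$. Since $F_1$ is cuspidal, only tuples of rank $j$ survive. The coefficients $a(S)$ of $F_1$ satisfy $|a(S)|e^{-\pi\tr(SY)}\le\|F\|_\infty(\det Y)^{-n/4}$. We unfold the action of $\GL_j(\Z)$, use $\tr(SY)\ge j(y_0\det S)^{1/j}$ on half of the remaining exponential, and evaluate the gamma integral. This region contributes
\begin{equation}\label{eq:large}
\preceq\|F\|_\infty\sum_S(\det S)^{(j+1)/2-n/4}\exp\big(-j(y_0\det S)^{1/j}\big),
\end{equation}
where $S$ runs over the sublattices of $e^{-1}T$ of rank $j$. They satisfy $(\det S)^{1/j}\ge R/je^2$. For $y\ge2$, the number of them with $\det S\le y^j$ is $\preceq y^{O(jn)}$.

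For part (2), take $y_0=R^{-j/2}$. Then \eqref{eq:small} is $\preceq R^{-jc/10}\|F\|_\infty$. If $R\ge n^C$, then \eqref{eq:large} is $\preceq R^{-jn}\|F\|_\infty$.

For part (1) with $j\ge2$, take $y_0=R^{-j(1-1/n)}$. Then \eqref{eq:small} is $\ll R^{4-c/2}$, and \eqref{eq:large} is smaller than any power of $R$.

For part (1) with $j=1$, take $y_0=R^{-2}$. Then \eqref{eq:small} is $\ll R^{2-c/2}$. The lattice $e^{-1}T$ has $\ll(y/R)^{m/2}$ nonzero vectors of norm at most $y$. So \eqref{eq:large} is $\ll(R^{1-n/4}+R^{2-c/2})\log(2R)$. This completes the proof of Proposition \ref{prop:low}. \qed

\end{document}
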